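\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,centering,text={6.5in,9in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\RP}{{\mathbb R}P}
\newcommand{\hh}{{\mathbf h}}
\newcommand{\area}{{\mathfrak a}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{A blind spot shared by all symplectic capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kerman and Liang showed that the Gutt--Hutchings capacities and the volume do not determine a star-shaped domain with smooth boundary. We prove that, in every dimension $2n\geq 6$, not even the collection of all symplectic capacities determines the interior of a smooth strictly convex domain. We construct continuum many such domains, arbitrarily close to a ball, each of which embeds symplectically into every enlargement of any other, although the interior of none embeds into another. In these dimensions this answers the recognition questions of Cieliebak, Hofer, Latschev and Schlenk for smooth convex domains, as well as Usher's question on the nondegeneracy of the symplectic Banach--Mazur distances. It also follows that no sequence of real Borel invariants classifies these interiors.

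In dimension four we obtain two weaker results. All capacities can be constant along a smooth family of pairwise non-symplectomorphic compact convex domains, and the Gutt--Hutchings capacities, the ECH capacities and the volume together do not determine the interior of a smooth toric domain.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{domain} is a compact subset of $\RR^{2n}=\CC^n$ which is the closure of its interior. A \emph{capacity} is any function of domains, or of their interiors, with values in $[0,\infty]$, such that $c(aX)=a^2c(X)$ and such that $c(X)\leq c(Y)$ whenever a Hamiltonian diffeomorphism maps $X$ into $Y$. No normalization is imposed. Examples are the Ekeland--Hofer, Gutt--Hutchings and ECH capacities, the $n$th root of the volume, and the functions which measure embeddings from, or into, a fixed symplectic manifold.

In \cite[\S3.6]{chls}, Cieliebak, Hofer, Latschev and Schlenk ask two questions. If $c(X)\leq c(Y)$ for all capacities, does $X$ embed into $Y$? If $c(X)=c(Y)$ for all capacities, are $X$ and $Y$ symplectomorphic? Kerman and Liang settled a version of the second question in which only the capacities of Gutt and Hutchings \cite{gh} and the volume are used. Their main theorem, \cite[Theorem 1.3]{kl}, gives a smooth family of smooth toric domains in $\RR^4$ along which these invariants are constant and whose members are pairwise non-symplectomorphic. Those domains are told apart by another capacity, the ninth ECH capacity. So one could still hope that a longer list of capacities would suffice. We show that none does.

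\subsection{Results} {\ }

\medskip
\noindent{\bf Do all capacities together determine the interior of a smooth convex domain?}
\medskip

The word \emph{interior} matters here. Eliashberg and Hofer \cite{eh} found smooth convex domains which are not symplectomorphic but have symplectomorphic interiors, and hence equal capacities. After recalling this, Usher asks in \cite[\S1.1]{us} whether two \emph{open} star-shaped domains must be symplectomorphic if their coarse, or fine, symplectic Banach--Mazur distance vanishes (on the logarithmic scale). There are positive results in other settings. Guggisberg and Ziltener \cite{gz} prove that capacities recognize certain exact manifolds having a boundary component of negative helicity. Embeddings into all enlargements of a target are also known to yield an embedding of the interior into the target when they come in a smooth family \cite{pv}, and when they go from a concave to a convex toric domain in $\RR^4$ \cite{cg}.

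Let $\ZZ_2$ denote the $2$-adic integers. We write its elements as $\xi=\sum_{k\geq0}\xi_k2^k$, with digits $\xi_k\in\{0,1\}$. The group with two elements is written $\ZZ/2$.

\begin{theorem}\label{main}
Let $n\geq3$. Every $C^\infty$-neighborhood of the ball $\{\pi|z|^2\leq1\}\subset\RR^{2n}$ contains a family $\{X_\xi\}_{\xi\in\ZZ_2}$ of strictly convex domains with smooth boundary, continuous in the $C^\infty$-topology, with the following properties.
\begin{enumerate}
\item[(a)] If $\xi$ and $\zeta$ differ in finitely many digits, then a Hamiltonian diffeomorphism of $\RR^{2n}$ maps $X_\xi$ onto $X_\zeta$.
\item[(b)] For all $\xi,\zeta\in\ZZ_2$ and $\epsilon\in(0,1)$ there is a Hamiltonian diffeomorphism $\Phi$ with
$$(1-\epsilon)X_\zeta\subset\Phi(X_\xi)\subset(1+\epsilon)X_\zeta.$$
\item[(c)] If $\Int X_\xi$ embeds symplectically into $X_\zeta$, then $1,\xi,\zeta,\xi\zeta$ are linearly dependent over $\QQ$.
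\end{enumerate}
\end{theorem}

Since $\ZZ_2$ contains continuum many algebraically independent elements, we get the following.

\begin{corollary}\label{all}
For $n\geq3$ there are continuum many smooth strictly convex domains in $\RR^{2n}$ on which the volume and all capacities agree, and such that the interior of none of them embeds symplectically into another. In particular, their interiors are pairwise non-symplectomorphic.
\end{corollary}

Thus, for $n\geq 3$, both questions from \cite{chls} have negative answers for interiors of smooth convex domains. By (b), so does Usher's question, for both distances.

\bigskip
\noindent{\bf Can numerical invariants other than capacities do better?}

\begin{corollary}\label{borel}
Let $n\geq3$ and let $I_1,I_2,\dots$ be real Borel functions on the space of smooth convex domains in $\RR^{2n}$, with its $C^\infty$-topology. Suppose that each $I_j$ agrees on domains related by a Hamiltonian diffeomorphism. Then there are two such domains on which all the $I_j$ and all capacities agree, and such that the interior of neither embeds symplectically into the other.
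\end{corollary}

\medskip
\noindent{\bf What remains true in dimension four?}
\medskip

We do not know whether Corollary \ref{all} holds for $n=2$. In that dimension we prove two weaker statements. The first keeps the smooth family of \cite{kl} and allows all capacities, but concerns the compact domains. It is a version for families of the phenomenon found in \cite{eh}.

\begin{theorem}\label{closed}
For every $n\geq2$ there is a smooth family $\{Y_t\}_{t\in[1,2]}$ of smooth strictly convex domains in $\RR^{2n}$ along which the volume and all capacities are constant, and no two members of which are symplectomorphic as manifolds with boundary.
\end{theorem}

The second concerns interiors, and adds the ECH capacities to the list in \cite{kl}.

\begin{theorem}\label{toric}
There are two concave toric domains in $\RR^4$ with smooth boundary which have the same Gutt--Hutchings capacities, ECH capacities and volume, but whose interiors are not symplectomorphic.
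\end{theorem}

The question of whether ECH capacities determine smooth star-shaped domains is raised in \cite[\S5.4]{kl}. Pairs with equal ECH capacities are known when corners are allowed: $E(1,2)$ and $P(1,1)$, or the recent example in \cite{hz}. These two pairs are distinguished by their Gutt--Hutchings capacities.

\subsection{Methods and Ideas}
To a smooth positive function $F$ on $\CP^{n-1}$ we associate
$$H_F(z)=\frac{\pi|z|^2}{F([z])},\quad H_F(0)=0,\qquad X_F=\{H_F\leq1\}.$$
The domains in Theorems \ref{main} and \ref{closed} have this form. Capacities cannot separate $X_F$ from $X_G$ if $G$ is a uniform limit of Hamiltonian images of $F$. (See \cite{fz} for related estimates.) The problem is to find a property of $\Int X_F$ which is lost in such a limit.

\medskip
\noindent{\bf Twisting and doubling.}
We thicken a wedge of two circles $\alpha$ and $\beta$, and place inside it a thinner copy whose $\beta$-circle winds twice. Before repeating this step we may or may not apply the Dehn twist $\alpha\mapsto\alpha+\beta$. The digits of $\xi$ record these choices, and the nested copies become sublevel sets of a function $F_\xi$. One twist of an inner copy is Hamiltonian isotopic to two twists of the copy around it. So finitely many twists can always be pushed outwards and removed.

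\medskip
\noindent{\bf What the interior remembers.}
The first homology groups of the nested copies form a chain of sublattices of $\ZZ^2$, which determines the $2$-adic line of slope $\xi$. Filtered symplectic homology with integer coefficients sees this chain. Placing the construction along $\RP^{n-1}\subset\CP^{n-1}$ forces every embedding to act nontrivially on it. The algebra here is classical. It is that of Pontryagin's torsion-free groups of rank two, and is akin to that of inequivalent spaces with the same $n$-type for all $n$ \cite{gr}.

\subsection{Organization}
Section \ref{twist} builds the nested copies. Section \ref{remember}, which is independent of it, shows that an embedding $\Int X_F\to X_G$ acts on the homology of sublevel sets. The results above are proved in Section \ref{proofs}, and Section \ref{open} lists what is left open.

\section{Twisting and doubling}\label{twist}

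Fix $d\geq2$. In the torus $\RR^2/\ZZ^2$ with coordinates $(u,v)$, consider the annuli $\Sigma_1=\{|v|\leq\frac1{10}\}$ and $\Sigma_2=\{|u|\leq\frac1{10}\}$. Let $B=\{z\in\CC^{d-1}\mid |z|\leq\frac1{10}\}$ and set
$$W=(\Sigma_1\cup\Sigma_2)\times B,\qquad V=\Sigma_1\times B\subset W.$$
The circles $\alpha=\{v=0,z=0\}$ and $\beta=\{u=0,z=0\}$ meet at the origin $o$. Let $\Gamma=\alpha\cup\beta$. Maps on $W$ are understood to extend to a neighborhood of it.

Choose a smooth $\nu\colon\RR/\ZZ\to\RR$ with $\nu(u)=u/2$ for $|u|\leq\frac15$ and $\nu'\leq\frac12$. The forms
$$-v\,du+d(v\,\nu(u))\ \text{ on }\Sigma_1,\qquad u\,dv-d(u\,\nu(v))\ \text{ on }\Sigma_2$$
agree on the overlap. Adding the radial primitive on $B$, we get a primitive $\lambda$ of the standard symplectic form $\omega$ on $W$ whose integrals over $\alpha$ and $\beta$ vanish. On $V$ its Liouville field is
$$\nu(u)\partial_u+(1-\nu'(u))v\,\partial_v+\tfrac12z\,\partial_z,$$
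and on $\Sigma_2\times B$ the roles of $u$ and $v$ are exchanged. For $\kappa\in(0,1]$ let $r_\kappa$ be the time $\log\kappa$ map of this field. Then $r_\kappa^*\lambda=\kappa\lambda$, and $r_\kappa$ maps each of $W$ and $V$ into itself. As $\kappa\to0$ it shrinks $W$ to $\Gamma$ and $V$ to $\alpha$.

We call an embedding $g\colon W\to W$ \emph{admissible of scale $\kappa$} if
\begin{itemize}
\item[(i)] $g^*\lambda-\kappa\lambda$ is exact,
\item[(ii)] the map $\kappa^{-1/2}Dg\colon W\to\Sp(2d)$, computed in the coordinates $(u,v,z)$, is null-homotopic,
\item[(iii)] $g=r_\kappa$ near $o$.
\end{itemize}
The maps $r_\kappa$ are admissible, and so are compositions of admissible embeddings.

Choose a smooth function $\rho$ with $\rho(u)=0$ for $u\leq\frac1{40}$, with $\rho(u)=1$ for $u\geq\frac1{20}$, and with $\int u\rho'(u)\,du=0$. The \emph{twist} $\tau\colon W\to W$ is given by
$$\tau(u,v,z)=(u,v+\rho(u),z)$$
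on $\Sigma_2\times B$, and is the identity elsewhere. It is admissible of scale $1$, because $\int_{\tau(\alpha)}\lambda=\int u\rho'=0$, it fixes $\beta$, and $D\tau$ is a shear. On $\pi_1(W,o)$ it acts by $\alpha\mapsto\beta\alpha$ and $\beta\mapsto\beta$.

We write $\Ham(U)$ for the group of time one maps of compactly supported Hamiltonians on $U$.

\begin{proposition}\label{relations}
There are admissible embeddings $e\colon W\to\Int W$ and $\iota\colon W\to\Int V$ with
$$e_*\alpha=\alpha,\quad e_*\beta=\beta^2,\qquad\iota_*\alpha=\alpha,\quad\iota_*\beta=1,$$
and elements $\psi\in\Ham(\Int W)$ and $\psi'\in\Ham(\Int V)$, such that
\begin{equation}\label{rel}
e\,\tau=\psi\,\tau^2e\qquad\text{and}\qquad\iota\,\tau=\psi'\iota.
\end{equation}
\end{proposition}

This rests on two instances of Gromov's $h$-principle for subcritical isotropic embeddings (see \cite{em}). We prove them, since we need control of whole neighborhoods of a graph. Below, $U$ stands for $\Int W$ or $\Int V$. We use the standard fact that an isotopy of embeddings $g_s$ of a compact codimension zero region into $U$, with $g_s^*\lambda-g_0^*\lambda$ exact, is induced by a compactly supported Hamiltonian isotopy of $U$.

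We also need to adjust the action $\int\lambda$ of a curve. A short segment $\{(u,0,0)\}$ of $\alpha$ can be replaced by the \emph{spiral}
\begin{equation}\label{spiral}
z_1=b(u)\,(\cos Mu+ic\sin Mu),\qquad |c|\leq1,
\end{equation}
where $b$ is a small bump function and the other coordinates are unchanged. This changes the action by $\frac12cM\int b^2$. For large $M$, varying $c$ therefore realizes any given bounded range of corrections inside a given neighborhood of the segment. The same applies to $\beta$.

\begin{lemma}\label{exist}
For $(U,m)=(\Int W,2)$ and for $(U,m)=(\Int V,0)$ there is an admissible $g\colon W\to U$ with $g_*\alpha=\alpha$ and $g_*\beta=\beta^m$.
\end{lemma}

\begin{proof}
By general position there is an embedded loop $\beta'\subset U$ in the class $\beta^m$ which agrees with $\beta$ near $o$ and meets $\alpha$ only at $o$. After inserting a spiral, it has action zero. Extend its velocity vector to a symplectic frame along $\beta'$ which is the coordinate frame near $o$. The map $\pi_1\Sp(2d-2)\to\pi_1\Sp(2d)$ is an isomorphism, as $d\geq2$. So, after twisting the last $2d-2$ vectors, this loop of frames is contractible.

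The isotropic neighborhood theorem gives a symplectic embedding of a neighborhood of $\beta$ which maps $\beta$ to $\beta'$, has this frame as its derivative, and is the identity near $o$. Extend it by the identity near $\alpha$. The result embeds a small neighborhood of $\Gamma$, and it is exact because both periods vanish. Let $g$ be its composition with $r_\kappa$ for a small $\kappa$.
\end{proof}

\begin{lemma}\label{unique}
Let $g_0,g_1\colon W\to U$ be admissible embeddings of the same scale which induce the same map $\pi_1(W,o)\to\pi_1(U,o)$. Then $\psi g_0=g_1$ near $\Gamma$ for some $\psi\in\Ham(U)$.
\end{lemma}

\begin{proof}
\emph{Step 1: matching the graphs.} The restrictions of $g_0$ and $g_1$ to $\Gamma$ are homotopic relative to a neighborhood of $o$. Since $\dim U\geq4$, a generic such homotopy is an isotopy of embeddings $\gamma_s\colon\Gamma\to U$. The actions of $\gamma_s(\alpha)$ and $\gamma_s(\beta)$ vanish for $s=0,1$, and we can make them vanish for all $s$. To do so, choose on each loop a stationary segment, away from $o$, with a neighborhood which the rest of $\gamma_s(\Gamma)$ never enters. Grow spirals \eqref{spiral} there with $c=0$. Then run the isotopy, with $c=c(s)$ chosen to cancel the actions. Finally, shrink the spirals again.

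The one-form $\omega(\partial_s\gamma_s,\cdot)$, defined along $\gamma_s(\Gamma)$, now vanishes near $o$ and has integral zero over both loops. Hence it is the differential along $\gamma_s(\Gamma)$ of a compactly supported function which vanishes near $o$ and depends smoothly on $s$. The resulting Hamiltonian isotopy induces $\gamma_s$ and preserves admissibility. So we may assume that $g_0=g_1$ on $\Gamma$.

\emph{Step 2: matching the germs.} The map $\phi=g_1^{-1}g_0$ is defined and symplectic near $\Gamma$. It fixes $\Gamma$ pointwise, it is the identity near $o$, and $D\phi|_\Gamma$ is null-homotopic. On a thin tube around $\alpha$ set
$$\phi_s=\delta_s^{-1}\phi\,\delta_s,\qquad\delta_s(u,v,z)=(u,s^2v,sz),\qquad s\in(0,1].$$
These maps are symplectic. Along $\alpha$ the derivative $D\phi$ fixes $\partial_u$, and so it preserves $dv=\omega(\partial_u,\cdot)$. By Taylor's theorem, $\phi_s$ extends smoothly to $s=0$, with
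$$\phi_0(u,v,z)=(u,\,v+q_u(z),\,A(u)z).$$
Here $A$ is a loop in $\Sp(2d-2)$ which is the identity near $u=0$, and $q_u$ is a quadratic form. For any loop $A$ there is exactly one family $q_u$ which makes this formula symplectic, and it depends smoothly on $A$ and $A'$. Our loop is contractible in $\Sp(2d)$, and hence in $\Sp(2d-2)$. Contracting it, we join $\phi$ to the identity through symplectic germs along $\alpha$ which fix $\alpha$ pointwise and are the identity near $o$.

Do the same along $\beta$. The two isotopies fit together to form a symplectic isotopy of a neighborhood of $\Gamma$. It is exact because it fixes $\Gamma$ pointwise. Its composition with $g_1$ joins $g_0$ to $g_1$ near $\Gamma$, and extends to a Hamiltonian isotopy of $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relations}]
Take $g$ from Lemma \ref{exist}, with $m=2$ or $m=0$. The embeddings $g\tau$ and $\tau^mg$ take values in $U$, and both induce $\alpha\mapsto\beta^m\alpha$, $\beta\mapsto\beta^m$. By Lemma \ref{unique}, if $\kappa$ is small then $g\tau r_\kappa$ and $\tau^mgr_\kappa$ differ by an element of $\Ham(U)$ on all of $W$. The admissible embeddings
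$$g\,r_{\kappa/s}\,\tau\,r_s,\qquad s\in[\kappa,1],$$
have constant scale and join $g\tau r_\kappa$ to $gr_\kappa\tau$. So these two also differ by an element of $\Ham(U)$. The map $gr_\kappa$ is the required $e$ when $m=2$, and the required $\iota$ when $m=0$.
\end{proof}

\subsection{The nested copies}
Let $c$ be an even cutoff function supported in $(-\frac1{10},\frac1{10})$ and equal to $1$ on a slightly smaller interval, with $uc'(u)<0$ wherever $0<c(u)<1$. Define
$$\chi(u,v,z)=\big(1-(1-c(u))(1-c(v))\big)\,c(|z|).$$
This function has compact support in $\Int W$, and $\chi\circ\tau=\chi$. It decreases strictly along the Liouville field wherever $0<\chi<1$. Hence $\frac12$ is a regular value, and the inclusion $\{\chi>\frac12\}\subset W$ is a homotopy equivalence. We choose $c$ so that $O=\Int\{\chi=1\}$ contains $e(W)$ and $\psi\in\Ham(O)$.

For $\xi\in\ZZ_2$ set
$$e^\xi_0=\mathrm{id},\qquad e_k^\xi=(\tau^{\xi_0}e)(\tau^{\xi_1}e)\cdots(\tau^{\xi_{k-1}}e),\qquad f_\xi=\sum_{k\geq0}\epsilon_k\,(e_k^\xi)_*\chi.$$
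Here, and below, pushforwards of functions are extended by zero. There are at most $2^k$ functions $(e_k^\xi)_*\chi$, so we can choose $\epsilon_k>0$ such that the $k$th term has $C^k$-norm at most $2^{-k}$ for every $\xi$. Then $\xi\mapsto f_\xi$ is a continuous map from $\ZZ_2$ to $C^\infty(W)$.

\begin{lemma}\label{lattice}
The number $t_k=\epsilon_0+\dots+\epsilon_{k-1}+\epsilon_k/2$ is a regular value of $f_\xi$, and $\{f_\xi>t_k\}=e_k^\xi(\{\chi>\frac12\})$. The image of the first homology of this set in $H_1(W;\ZZ)=\ZZ\alpha\oplus\ZZ\beta$ is
$$\Lambda_k^\xi=\{(p,q)\in\ZZ^2\mid q\equiv p\,\xi\mod2^k\}.$$
\end{lemma}

\begin{proof}
The first two claims follow from $e_{k+1}^\xi(W)\subset e_k^\xi(O)$. For the last, note that $\tau^{\xi_j}e$ acts on homology by $\alpha\mapsto\alpha+\xi_j\beta$ and $\beta\mapsto2\beta$. So $e_k^\xi$ sends $\alpha$ to $\alpha+(\sum_{j<k}\xi_j2^j)\beta$, and $\beta$ to $2^k\beta$.
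\end{proof}

\begin{lemma}\label{digits}
If $\xi$ and $\zeta$ differ in finitely many digits, then an element of $\Ham(\Int V)$ takes $\iota_*f_\zeta$ to $\iota_*f_\xi$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the group generated by $\tau$ and $\Ham(O)$. It preserves $\chi$. For each $\sigma\in\mathcal G$ there are $\hat\sigma\in\mathcal G$ and $\check\sigma\in\Ham(\Int V)$ with
$$e\,\sigma=\hat\sigma\,e,\qquad\iota\,\sigma=\check\sigma\,\iota.$$
Indeed, the elements with this property form a subgroup. It contains $\tau$ by \eqref{rel}, and it contains $\Ham(O)$ because $e$ and $\iota$ are conformally symplectic.

We claim that for all $\xi$ and $N$ there is a $\sigma\in\mathcal G$ such that
$$\sigma e^N=e_N^\xi\qquad\text{and}\qquad(\sigma e^k)_*\chi=(e_k^\xi)_*\chi\quad\text{for }0\leq k\leq N.$$
For $N=0$ take the identity. If $\sigma'$ works for $N-1$ and the digits $\xi_1,\xi_2,\dots$, set $\sigma=\tau^{\xi_0}\widehat{\sigma'}$. Then $\sigma_*\chi=\chi$, and $\sigma e^k=(\tau^{\xi_0}e)\,\sigma'e^{k-1}$ for $k\geq1$. This proves the claim.

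Let $\xi'$ be obtained from $\xi$ by setting the first $N$ digits to zero. The claim gives $f_\xi=\sigma_*f_{\xi'}$, and hence $\iota_*f_\xi=\check\sigma_*\iota_*f_{\xi'}$. The same holds for $\zeta$, and $\xi'=\zeta'$ when $N$ is large.
\end{proof}

\section{What the interior remembers}\label{remember}

We say that $F\colon\CP^{n-1}\to\RR$ is \emph{nearly constant} if $\frac34<F<\frac54$ and the eigenvalues of the Hessian of $H_F$ on $\CC^n\smallsetminus\{0\}$ lie in $[\pi,\frac52\pi]$. This holds when $F$ is $C^2$-close to $1$, and it implies that $X_F$ is strictly convex.

\begin{proposition}\label{transfer}
Let $F$ and $G$ be nearly constant, and let $\phi\colon\Int X_F\to\Int X_G$ be a symplectic embedding. For each common regular value $b\in(\frac12,\frac32)$ of $F$ and $G$, and for coefficients in $\ZZ$ or $\ZZ/2$, there is a degree preserving homomorphism
$$\phi^b\colon H_*(\{G<b\})\to H_*(\{F<b\}).$$
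These homomorphisms commute with the inclusions of sublevel sets, with the Bockstein $H_*(\,\cdot\,;\ZZ/2)\to H_{*-1}(\,\cdot\,;\ZZ)$, and with the maps to $H_*(\CP^\infty)$ induced by inclusion.
\end{proposition}

The $\phi^b$ are transfer maps in a version of filtered $S^1$-equivariant symplectic homology. Their construction follows the scheme of Floer and Hofer \cite{fh} and Traynor \cite{tr}. We need integer coefficients and very degenerate functions $F$, so we carry it out directly on sublevel sets of the action functional, with a homology theory in the style of \cite{gg}.

\subsection{Sublevel sets of the action}
Let $E=H^{1/2}(\RR/\ZZ,\CC^n)$, with $S^1$ acting by time shift. For $x=\sum x_me^{2\pi imt}$ set
$$\|x\|^2=|x_0|^2+\pi\sum|m||x_m|^2,\qquad\area(x)=\pi\sum m|x_m|^2=\|x^+\|^2-\|x^-\|^2,$$
where $x^\pm$ collect the modes with $\pm m>0$. For $N\geq0$ let $E_N$ be the closed span of the modes $m>-N$. Then $E_N=L_N\oplus E_0$, where $L_N$ is spanned by the modes $-N<m\leq0$ and has real dimension $2nN$. For invariant open sets $O'\subset O\subset E$ define
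$$\hh_j(O,O')=\varprojlim_N H^{S^1}_{j+2nN}(O\cap E_N,O'\cap E_N).$$
The limit is taken along the Gysin maps of the subspaces $E_N\subset E_{N+1}$, whose normal spaces are complex. These groups are functorial for inclusions and carry a natural Bockstein. The same definition applies to open subsets of $[0,1]\times E$.

We consider families of functionals $A_s=\area+P_s$, $s\in[0,1]$, where
\begin{equation}\label{family}
P_s(x)=\int_0^1H_s(x)\,dt+c(s)\,K\Big(\int_0^1H_F(x)\,dt\Big).
\end{equation}
Here $H_s\geq0$ is a smooth family of functions supported in a fixed compact set, $c\geq0$ is smooth, and $K\geq0$ is a smooth compactly supported function on $[0,\infty)$. Each $P_s$ is bounded and has a bounded Lipschitz gradient on $L^2$. For $b\in(\frac12,\infty]$ put
$$\hh^b(A)=\hh(\{A<b\},\{A<\tfrac12\}).$$
If $A\geq A'$ and $b\leq b'$, inclusion induces a \emph{monotonicity map} $\hh^b(A)\to\hh^{b'}(A')$.

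There is also a canonical map $\theta\colon H_*(\CP^\infty)\to\hh^\infty(A_s)$. To define it, note that $A_s(y)<\frac12$ for all $s$ and all $y\in L_N$ of norm greater than some $R$. Indeed, either $\|y^-\|^2\geq\sup P_s$, or else $y^-$ is bounded and $y_0$ is large, in which case $P_s(y)$ is small. The Thom isomorphism and inclusion give maps
$$H_j(\CP^\infty)\cong H^{S^1}_{j+2nN}(L_N,\{\|y\|>R\})\to H^{S^1}_{j+2nN}(E_N,\{A_s<\tfrac12\}\cap E_N).$$
They are independent of $R$ and compatible with the Gysin maps, and so they define $\theta$. It commutes with monotonicity maps.

\begin{lemma}\label{transport}
If $\frac12$ and $b$ are not critical values of any $A_s$, there is a canonical \emph{transport} isomorphism $\hh^b(A_0)\cong\hh^b(A_1)$. Transport commutes with $\theta$, with the Bockstein, and with the monotonicity maps between two such families $A_s\geq A_s'$ at levels $b\leq b'$.
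\end{lemma}

\begin{proof}
Let $\nabla_N$ be the gradient of the restriction to $E_N$. Suppose that $s_j\to s$, $N_j\to\infty$, $x^j\in E_{N_j}$, $\nabla_{N_j}A_{s_j}(x^j)\to0$ and $A_{s_j}(x^j)\to a>0$. We claim that $a$ is a critical value of $A_s$.

Since $\nabla\area(x)=2x^+-2x^-$ and $\nabla P_s$ is bounded, the parts $(x^j)^\pm$ are bounded. If the constant terms tended to infinity along a subsequence, then $P_{s_j}(x^j)$ and $\nabla P_{s_j}(x^j)$ would tend to zero. This would force $(x^j)^\pm\to0$ and $a=0$. So $x^j$ is bounded in $E$, and a subsequence converges in $L^2$. Along it $\nabla P_{s_j}(x^j)$ converges, and therefore $x^j$ converges in $E$ to a critical point of $A_s$. This proves the claim.

Hence, for large $N$, the norm of $\nabla_NA_s$ is bounded away from zero near the levels $\frac12$ and $b$. (For $b=\infty$ only the level $\frac12$ is relevant.) Let $\eta$ be a cutoff function equal to $1$ near these levels and supported close to them. The vector field
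$$\partial_s-\eta(A_s)\,(\partial_sA_s)\,\frac{\nabla_NA_s}{\|\nabla_NA_s\|^2}$$
on $[0,1]\times E_N$ is invariant, bounded and locally Lipschitz, and it preserves $A_s(x)$ near both levels. Its flow trivializes the pair
$$\big(\{(s,x)\mid A_s(x)<b\},\ \{(s,x)\mid A_s(x)<\tfrac12\}\big)$$
over $[0,1]$. So the inclusions of the slices $s=0$ and $s=1$ into this pair induce isomorphisms on $\hh$. Transport is the first followed by the inverse of the second. The compatibilities hold because all the maps involved are induced by inclusions.
\end{proof}

\subsection{The computation near the ball}
Fix a nearly constant $F$. Write $x=y+ze^{2\pi it}+w$, where $y$ contains the modes $m\leq0$ and $w$ the modes $m\geq2$. For $0<T\leq\frac32$ set
$$Q_T(x)=\area(x)-T\int_0^1H_F(x)\,dt,\qquad q_T(z)=Q_T(ze^{2\pi it})=\pi|z|^2\Big(1-\frac{T}{F([z])}\Big),$$
$$Z_T=\{x\in E\mid y\neq0\ \text{ or }\ q_T(z)<0\}.$$
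Up to scaling, the nonzero critical points of $Q_T$ are the closed characteristics of action $T$ on $\partial X_F$.

\begin{lemma}\label{saddle}
Let $0<T\leq\frac32$.
\begin{itemize}
\item[(i)] The nonzero critical points of $Q_T$ are the loops $ze^{2\pi it}$ for which $[z]$ is a critical point of $F$ with value $T$.
\item[(ii)] We have $\{Q_T<0\}\subset Z_T$, and in each $E_N$ this inclusion induces an isomorphism on equivariant homology.
\end{itemize}
\end{lemma}

\begin{proof}
The function $Q_T(y,z,w)$ is uniformly concave in $y$. It is uniformly convex in $w$, because $\area(w)\geq2\pi\|w\|_{L^2}^2$ and $\frac32\cdot\frac52\pi<4\pi$. Since $\nabla H_F(ze^{2\pi it})=e^{2\pi it}\nabla H_F(z)$, its derivatives in $y$ and $w$ vanish at $(0,z,0)$. A strictly concave-convex function has at most one critical point. So every critical point of $Q_T$ has $y=w=0$, and (i) follows from the formula for $q_T$.

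Let $\bar Q(y,z)=\min_wQ_T(y,z,w)$. The minimizer is unique and depends continuously on $(y,z)$. So, by convexity, forgetting $w$ is an equivariant homotopy equivalence $\{Q_T<0\}\to\{\bar Q<0\}$. The function $\bar Q$ is concave in $y$, and for some $\mu>0$ we have
$$\bar Q(0,z)=q_T(z),\qquad\bar Q(y,z)\leq Q_T(y,z,0)\leq q_T(z)-\mu\|y\|^2.$$
Thus $\{\bar Q<0\}\subset\{y\neq0\text{ or }q_T(z)<0\}$. The dilations $y\mapsto\ell y$ with $\ell\geq1$ map each of these two sets into itself. For large $\ell$ they push any given compact subset of the second into the first. This proves (ii).
\end{proof}

By excision, the pair $(Z_T,\{y\neq0\})$ has, in $E_N$, the same homology as the product of $(L_N,L_N\smallsetminus\{0\})$ with $\{(z,w)\mid q_T(z)<0\}$. The last set retracts equivariantly onto the Hopf preimage of $\{F<T\}$, on which $S^1$ acts freely. So the Thom isomorphism gives
\begin{equation}\label{thom}
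\hh(Z_T,\{y\neq0\})=H_*(\{F<T\}),\qquad\hh(E,\{y\neq0\})=H_*(\CP^\infty),
\end{equation}
compatibly with inclusions. It is convenient to set $\{F<\infty\}=\CP^\infty$.

A \emph{profile} is a smooth nonincreasing function $K\geq0$ on $[0,\infty)$ with compact support in $[0,1)$ such that, for some $\frac23<r_0<r_1<1$, it equals a constant $C>\frac32$ on $[0,r_0]$, is concave on $[0,r_1]$ and is convex on $[r_1,\infty)$. It is \emph{adapted} to $b\in(\frac12,\frac32)$ if $[b,b/r_0]$ lies below $\frac32$ and contains no critical value of $F$. Every profile is adapted to $\infty$. Given finitely many regular values of $F$ in $(\frac12,\frac32)$, any compactly supported function on $\Int X_F$ lies below $K\circ H_F$ for some $K$ adapted to all of them. We write $A_H=\area+\int H$.

\begin{lemma}\label{compute}
If $K$ is adapted to $b$, then $\frac12$ and $b$ are not critical values of $A_{K\circ H_F}$, and there is an isomorphism
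$$\hh^b(A_{K\circ H_F})\cong H_*(\{F<b\}).$$
These isomorphisms commute with the Bockstein. For $K\geq K'$ and $b\leq b'$ they turn the monotonicity map into the map induced by $\{F<b\}\subset\{F<b'\}$. For $b=\infty$ the isomorphism is the inverse of $\theta$.
\end{lemma}

\begin{proof}
Let $r(x)=\int H_F(x)\,dt$ and consider the family
$$A_s(x)=\area(x)+(1-s)\int_0^1K(H_F(x))\,dt+s\,K(r(x)).$$
It has the form \eqref{family}, and it is monotone in $K$. Let $a$ denote $\frac12$, or $b$ if $b$ is finite.

The velocity of a critical point $x$ of $A_s$ is pointwise a multiple of the Hamiltonian vector field of $H_F$. So $H_F(x(t))$ is a constant $r$. Then $x$ is a critical point of $\area-T\int H_F$ with $T=-K'(r)$, and $A_s(x)=K(r)+rT$. The function $K-rK'$ is at least $C>a$ on $[0,r_1]$, and it is nonincreasing on $[r_1,\infty)$. It vanishes for $r\geq1$. For $r\in[r_1,1]$, convexity gives $0\leq K(r)\leq(1-r)T$, so that $A_s(x)\in[r_0T,T]$. If $A_s(x)=a$, then $x\neq0$ and $T\in[a,a/r_0]$. This contradicts Lemma \ref{saddle}(i), since $K$ is adapted and $1/(2r_0)<\frac34<F$. So Lemma \ref{transport} identifies $\hh^b(A_{K\circ H_F})$ with $\hh^b(A_1)$.

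We have $A_1(x)<a$ if and only if $x\neq0$ and
$$\frac{\area(x)}{r(x)}<g_a(r(x)),\qquad\text{where }\ g_a(r)=\frac{a-K(r)}{r}.$$
The left side is constant along rays. Since $g_a'=(K-rK'-a)/r^2$, the function $g_a$ increases up to some point $r_a$ and is nonincreasing after it. Its maximum $T_a$ lies in $[a,a/r_0]$. Hence $\{A_1<a\}\subset\{Q_{T_a}<0\}$, and both sets retract radially onto $\{Q_{T_a}<0,\ r=r_a\}$. As $Z_{T_{1/2}}=\{y\neq0\}$, Lemma \ref{saddle}(ii) and \eqref{thom} show that inclusion induces an isomorphism
$$\hh^b(A_1)\to\hh(Z_{T_b},\{y\neq0\})=H_*(\{F<T_b\}).$$
Finally, $\{F<b\}\subset\{F<T_b\}$ is a homotopy equivalence because $K$ is adapted. For $b=\infty$ we use $E$ in place of $Z_{T_b}$.

All these identifications come from transport and inclusions, and $T_b$ is nondecreasing in $b$ and nonincreasing in $K$. This gives the compatibility with the Bockstein and with monotonicity. The composition of $\theta$ with the map to $\hh(E,\{y\neq0\})$ is the Thom isomorphism in \eqref{thom}, which gives the last claim.
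\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Fix, once and for all, a smooth path of symplectic embeddings $\phi_s\colon\Int X_F\to\CC^n$ from the inclusion to $\phi$. For example, follow a path in $\Sp(2n)$ to $D\phi(0)$ and then use the maps $z\mapsto(\phi(sz)-\phi(0))/s+s\phi(0)$.

Let $K$ be adapted to $b$ for $F$, and let $H=K\circ H_F$. The functions $(\phi_s)_*H$ are supported in a fixed compact set. The nonzero critical values of $A_{(\phi_s)_*H}$ are actions of periodic orbits in $\phi_s(\Int X_F)$. They do not depend on $s$, because $\Int X_F$ is simply connected. So Lemma \ref{transport} applies to this family. Choose $\tilde K$, adapted to $b$ for $G$, with $\tilde K\circ H_G\geq\phi_*H$. Define $\phi^b$ as the composition
$$H_*(\{G<b\})\cong\hh^b(A_{\tilde K\circ H_G})\longrightarrow\hh^b(A_{\phi_*H})\cong\hh^b(A_H)\cong H_*(\{F<b\}).$$
By Lemmas \ref{transport} and \ref{compute}, it does not change when $K$ and $\tilde K$ are replaced by larger choices. Any two choices are dominated by a third, so $\phi^b$ is independent of them. It commutes with the Bockstein. Given $b<b'\leq\infty$, we can use profiles adapted to both levels, and so $\phi^b$ and $\phi^{b'}$ commute with the inclusions. Finally, $\phi^\infty$ is the identity of $H_*(\CP^\infty)$, because transport and monotonicity commute with $\theta$.
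\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{closed} and \ref{toric}}\label{proofs}

\subsection{Preliminaries}
We use the following standard lifting property.

\begin{lemma}\label{lift}
For each Hamiltonian diffeomorphism $\sigma$ of $\CP^{n-1}$ there is a $\Phi\in\Ham(\CC^n)$ such that $\Phi(X_F)=X_{F\circ\sigma^{-1}}$ whenever $\frac12<F<2$.
\end{lemma}

\begin{proof}
Give $\CP^{n-1}$ the form obtained by reducing $\{\pi|z|^2=1\}$, and let $S_t$ generate $\sigma$. Let $\eta$ have compact support in $(0,\infty)$, with $\eta(r)=r$ on $[\frac12,2]$. The flow of $\eta(\pi|z|^2)S_t([z])$ preserves $|z|$. On each sphere $\{\pi|z|^2=r\}$ with $r\in[\frac12,2]$ it covers the flow of $S_t$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use Section \ref{twist} with $d=n-1$. Choose a smooth $\chi_*\colon\CP^{n-1}\to[0,1]$ which equals $1$ near $\RP^{n-1}$, has $\frac12$ as a regular value, and is such that $U_*=\{\chi_*>\frac12\}$ is a tubular neighborhood of $\RP^{n-1}$. By the isotropic neighborhood theorem, a neighborhood of $\alpha$ in $V$ is symplectomorphic to a neighborhood of $\RP^1$ in $\CP^{n-1}$. Composing with some $r_\kappa$, we get a conformally symplectic embedding
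$$j\colon V\to\Int\{\chi_*=1\},\qquad j(\alpha)=\RP^1.$$
For $\delta>0$ set
$$F_\xi=1-\delta\big(\chi_*+(j\iota)_*f_\xi\big),\qquad X_\xi=X_{F_\xi}.$$
The family $f_\xi$ is compact in $C^\infty$. So, for small $\delta$, all the $F_\xi$ are nearly constant and lie in a prescribed neighborhood of $1$.

Part (a) follows from Lemmas \ref{digits} and \ref{lift}. For (b), let $\xi'$ have the first $N$ digits of $\zeta$ and the remaining digits of $\xi$. By (a), $X_{\xi'}$ is a Hamiltonian image of $X_\xi$, and $F_{\xi'}\to F_\zeta$ as $N\to\infty$.

For (c), let $\phi\colon\Int X_\xi\to X_\zeta$ be a symplectic embedding. Its image is open, so it lies in $\Int X_\zeta$. By Lemma \ref{lattice}, the numbers
$$b_*=1-\delta/2\qquad\text{and}\qquad b_k=1-\delta(1+t_k),\quad k\geq0,$$
are regular values of both $F_\xi$ and $F_\zeta$. For both functions the sublevel set at $b_*$ is $U_*$, and the sublevel set at $b_0$ is $U_0=j\iota(\{\chi>\frac12\})$. We identify $H_1(U_0;\ZZ)$ with $H_1(W;\ZZ)=\ZZ^2$. Let $M\colon\ZZ^2\to\ZZ^2$ be the degree one part of $\phi^{b_0}$. Since $\phi^{b_k}$ and $\phi^{b_0}$ commute with inclusions, Lemma \ref{lattice} gives
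\begin{equation}\label{lat}
M(\Lambda_k^\zeta)\subset\Lambda_k^\xi\qquad\text{for all }k.
\end{equation}

We claim that $M\neq0$. As $n\geq3$, both maps in
$$H_2(\CP^\infty;\ZZ/2)\longleftarrow H_2(\RP^{n-1};\ZZ/2)\longrightarrow H_1(\RP^{n-1};\ZZ)$$
are isomorphisms of groups of order two. The left one is induced by inclusion, and is nonzero because the complexification of the real tautological line bundle $\ell$ has $w_2=w_1(\ell)^2\neq0$. The right one is the Bockstein. By Proposition \ref{transfer}, $\phi^{b_*}$ is therefore the identity on $H_2(U_*;\ZZ/2)$, and hence on $H_1(U_*;\ZZ)$. The class $\alpha\in H_1(U_0;\ZZ)$ maps to the generator of $H_1(U_*;\ZZ)$, and so $M\alpha$ does as well. This proves the claim.

Write $M(p,q)=(m_1p+m_2q,\ m_3p+m_4q)$. Applying \eqref{lat} to $(1,\sum_{i<k}\zeta_i2^i)$ and letting $k\to\infty$, we obtain
$$m_3+m_4\zeta=(m_1+m_2\zeta)\,\xi\qquad\text{in }\ZZ_2.$$
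The integers $m_i$ are not all zero, so this is the required relation. \qed

\begin{proof}[Proof of Corollary \ref{borel}]
The digits of $\xi$ are independent for the Haar measure on $\ZZ_2$. The function $\xi\mapsto I_j(X_\xi)$ is Borel and, by Theorem \ref{main}(a), it is unchanged when finitely many digits are altered. By Kolmogorov's zero-one law, all these functions are constant on a single set $S$ of full measure. Pick $\xi\in S\smallsetminus\QQ$ and $\zeta\in S\smallsetminus\QQ(\xi)$. Then $1,\xi,\zeta,\xi\zeta$ are linearly independent, and parts (b) and (c) apply.
\end{proof}

\subsection{Proof of Theorem \ref{closed}}
Identify the ball of radius $2$ in $\CC^{n-1}$ with an open subset of $\CP^{n-1}$ by a conformally symplectic chart. Let $\eta\geq0$ be a bump function supported in the unit ball, with $\eta(0)=1$, whose only critical point in $\{\eta>0\}$ is the origin. For $t\in[1,2]$ and $k\geq1$ put
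$$p_k(t)=(k^{-t},0,\dots,0),\qquad \ell_k=\tfrac13(k+1)^{-3}.$$
Since $k^{-t}-(k+1)^{-t}\geq(k+1)^{-3}$, the closed balls of radius $\ell_k$ about the points $p_k(t)$ are disjoint. Define
$$F_t(w)=1+\delta\sum_{k\geq1}2^{-k}\,\eta\Big(\frac{w-p_k(t)}{\ell_k}\Big),\qquad Y_t=X_{F_t}.$$
Each derivative in $(t,w)$ of the $k$th bump grows at most polynomially in $k$. So the family is smooth, and it is nearly constant for small $\delta$.

Given $s$, $t$ and $N$, the simultaneous translation of the first $N$ balls extends to a Hamiltonian isotopy of $\CP^{n-1}$. It takes $F_s$ to a function within $2^{1-N}\delta$ of $F_t$. By Lemma \ref{lift}, $Y_s$ and $Y_t$ satisfy inclusions as in Theorem \ref{main}(b). So their volumes and all their capacities agree.

By Lemma \ref{saddle}(i), $\partial Y_t$ has exactly one closed characteristic $C_k(t)$ of action $1+2^{-k}\delta$, namely the Hopf circle over $p_k(t)$. These circles converge to a circle $C_\infty$, and the distance from $C_k(t)$ to $C_\infty$ is comparable to $k^{-t}$. A symplectomorphism $Y_s\to Y_t$ preserves closed characteristics and their actions. So it maps $C_k(s)$ to $C_k(t)$ for all $k$, and hence $C_\infty$ to itself. It is bi-Lipschitz, so $k^{-s}$ is comparable to $k^{-t}$. Therefore $s=t$. \qed

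\subsection{Proof of Theorem \ref{toric}}
Let $h\colon[0,R]\to[0,R]$ be a smooth decreasing involution with $h''>0$. The toric domain
$$D_h=\{(z_1,z_2)\mid\pi|z_1|^2\leq R,\ \pi|z_2|^2\leq h(\pi|z_1|^2)\}$$
is concave and symmetric, and its boundary is smooth. For $p,q\geq0$ set
$$s_h(p,q)=\min_x\,(px+qh(x)).$$
We use three known facts.

\begin{itemize}
\item[(1)] The $k$th Gutt--Hutchings capacity of $D_h$ is $s_h(\lceil\frac{k+1}2\rceil,\lfloor\frac{k+1}2\rfloor)$. This is the simplification in \cite{kl} of the formula from \cite{gh}.
\item[(2)] The ECH capacities of $D_h$ are determined by the multiset of its weights \cite{choi}. Each triangle of the weight expansion is cut out by the supporting lines with normals $v$, $v'$ and $v+v'$, where $\{v,v'\}\subset\ZZ_{\geq0}^2$ is a basis of $\ZZ^2$. So the weights are the nonzero numbers
$$s_h(v+v')-s_h(v)-s_h(v'),$$
indexed by these bases.
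\item[(3)] Let $D$ be a smooth star-shaped domain, and suppose that $0<a<b$ are not actions of closed characteristics. The symplectic homology of $\Int D$ over $\ZZ/2$ in the action window $[a,b)$ is a symplectomorphism invariant of $\Int D$. It vanishes if no action lies in the window. If exactly one action does, and the corresponding orbits form a Morse--Bott manifold, then it is the homology of that manifold, up to grading \cite{fh,cfhw,po}.
\end{itemize}

Choose $h$ with $h'(0)<-5$ which is a quadratic polynomial on the interval where $-5\leq h'\leq-3$. Let $I=\{-4<h'<-3\}$ and let $\ell$ be its length. Then $I-\ell=\{-5<h'<-4\}$. For $x\in I$ we have $h'(x-\ell)=h'(x)-1$, and hence
\begin{equation}\label{shear}
h(x-\ell)=h(x)-x+\mathrm{const}.
\end{equation}
Let $\eta\geq0$ be a bump function supported in $I$ and equal to $1$ near the point where $h'=-\frac72$. For small $\delta>0$, define $h_1$ and $h_2$ to the left of the fixed point of $h$ by
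$$h_1(x)=h(x)+\delta\eta(x),\qquad h_2(x)=h(x)+\delta\eta(x+\ell),$$
and extend them as involutions. These are symmetric perturbations of the kind used in \cite{kl}. The domains $D_{h_1}$ and $D_{h_2}$ have the same volume.

Let $C$ be the cone spanned by $(3,1)$ and $(4,1)$, and let $S(p,q)=(p+q,q)$. The function $s_{h_1}$ differs from $s_h$ only in the interior of $C$ and of its mirror image. The function $s_{h_2}$ differs from $s_h$ only in the interior of $S(C)$ and of its mirror image. By (1), the Gutt--Hutchings capacities of the two domains agree.

By \eqref{shear}, the functions $s_{h_2}\circ S-s_{h_1}$ and $s_{h_1}\circ S-s_{h_2}$ are linear on $C$. So the weights of $h_1$ indexed by bases in $C$ are the weights of $h_2$ indexed by bases in $S(C)$, and conversely. The same holds in the mirror cones. The cones spanned by bases in $\ZZ^2_{\geq0}$ arise from the quadrant by repeated subdivision at $v+v'$. So, for any other basis, none of $v$, $v'$ and $v+v'$ lies in the interior of one of these four cones, and the weight is that of $h$. By (2), the ECH capacities agree.

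It remains to distinguish the interiors. The closed characteristics of $\partial D_h$ are the covers of the two axis circles, whose actions are multiples of $R$, and one Morse--Bott torus of action $s_h(p,q)$ for each pair of positive integers with $h'(0)<-p/q<h'(R)$. The same description applies to $h_1$ and $h_2$. Only finitely many actions lie below any bound. Let $a=s_h(7,2)$, and take $\delta$ so small that $\partial D_h$ has no action in $(a,a+3\delta]$.

The perturbations can only increase actions. Up to reflection, every pair they affect has $p\geq7$ and $q\geq2$. Unless it is $(7,2)$, such a pair has $s_h(p,q)>a$, and hence $s_h(p,q)>a+3\delta$. Moreover,
$$s_{h_1}(7,2)=a+2\delta,\qquad s_{h_2}(7,2)=a.$$
So $[a+\delta,a+3\delta]$ contains no action of $\partial D_{h_2}$, while it contains exactly one action of $\partial D_{h_1}$, carried by two Morse--Bott tori. By (3), the interiors are not symplectomorphic. \qed

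\section{Further Questions}\label{open}

\subsection{Dimension four}
The proof of Theorem \ref{main} needs room in $\CP^{n-1}$ to double a loop and to isotope graphs. There is no such room in $\CP^1$, and Theorems \ref{closed} and \ref{toric} leave the following open.

\begin{question}
If all capacities agree on two smooth star-shaped domains in $\RR^4$, are their interiors symplectomorphic?
\end{question}

\subsection{Paths and nondegenerate boundaries}
The family in Theorem \ref{main} is indexed by a Cantor set, while the members of the smooth family in Theorem \ref{closed} are distinguished by means of their boundaries.

\begin{question}
If all capacities are constant along a smooth path of smooth star-shaped domains, is the symplectomorphism type of the interior constant?
\end{question}

The information which separates the $X_\xi$ is stored at an accumulation point of the action spectrum.

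\begin{question}
Do all capacities together determine the interior among star-shaped domains whose closed characteristics are nondegenerate?
\end{question}

\end{document}
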